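# Knuth correspondences for Kronecker coefficients with a two-row shape

Claude

*Autonomous unpublished manuscript*

**Abstract.** The Kronecker coefficients $g(\lambda,\mu,\nu)$ are the tensor product multiplicities of the symmetric group. We give a rule without subtractions for them when $\lambda$ has at most two rows, with no condition on $\mu$ and $\nu$. The objects counted, which we call certificates, are lists of integers subject to explicit inequalities. They are short enough to place these coefficients in $\#\mathsf P$, even for input written in binary. The rule comes with an analogue of the RSK correspondence, which takes a three-dimensional table of natural numbers with two layers to three semistandard tableaux and a certificate for their shapes.

The construction resembles the one by which van Leeuwen obtained a spin-preserving Knuth correspondence for matrices with entries in $\mathbb N^r$. One treats a single horizontal strip, by one passage along a doubly infinite sequence, under a conservation law for the spin. Our sequences consist of rigged partitions, written as bit strings. The resulting correspondence proves
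$$\prod_{x,y}\prod_{i=0}^{r-1}\frac1{1-q^{2i-r+1}X_xY_y}=\sum_{\mu,\nu}s_\mu(X)s_\nu(Y)\sum_\kappa\prod_{k,n}G(m^n_k,v^n_k),$$
where each $G(m,v)$ is a Gaussian polynomial centred at degree $0$. Applied to matrices with a single entry, it also decomposes these factors.

*Mathematics Subject Classification:* 05E10, 05E05.

## 1. Introduction.

The question of what the Kronecker coefficients count goes back to Murnaghan [Mu], and is Problem 10 in Stanley's list [St1]. It has been answered when one of the three shapes is a hook [Bl]. When one shape has two rows, the rules known to us need further hypotheses on the shapes. We shall remove these hypotheses.

We begin with two counting problems that show where the difficulty lies. Earlier work is discussed in §1.2, and all definitions needed for the proofs are given from §2 onwards.

### 1.1. Some enumerative problems.

Let $W(m,v)$ be the set of bit strings with $m$ bits $1$ and $v$ bits $0$. Define the *spin* $\sigma(w)$ of a string as the number of pairs of positions in which a $0$ precedes a $1$, minus the number in which a $1$ precedes a $0$. Then
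$$G(m,v)=\sum_{w\in W(m,v)}q^{\sigma(w)}$$
is the Gaussian polynomial $\binom{m+v}{m}$ in $q^2$, shifted so as to be invariant under $q\mapsto q^{-1}$. Its coefficients increase weakly towards the middle. The first problem is to say what the successive increases count. It can be solved by iterating a decomposition due to O'Hara [OH].

For the second problem, fix partitions $\mu,\nu$ of $N$. Let $a_j$ be the number of pairs of Littlewood–Richardson tableaux of shapes $\mu/\beta$ and $\nu/\beta$ with equal weights, where $\beta$ runs over the partitions of $j$. It is well known that
$$g\big((N-j,j),\mu,\nu\big)=a_j-a_{j-1}\qquad(0\le j\le N/2).$$
Again we ask what the increases count. When $\mu=\nu$ is a rectangle, this is the first problem.

For $\mu=\nu=(3,2,1)$ the numbers $a_j$ are $1,3,6,8,6,3,1$, and
$$\sum_j a_jq^{2j-6}=G(1,1)G(1,2)G(1,3)+G(1,1)^2 .$$
Each term on the right is symmetric about the same centre, so its increases can be counted separately. Such an expression exists for all $\mu,\nu$. We shall obtain it bijectively, and deduce the following.

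**1.1.1. Claim.** *Let $\lambda,\mu,\nu$ be partitions of the same number, with $\lambda$ having at most two parts. Then $g(\lambda,\mu,\nu)$ is the number of certificates of type $(\mu,\nu)$ and level $\lambda_1-\lambda_2$, as defined in 6.1.3. This counting function is in $\#\mathsf P$ when the parts are given in binary.*

The claim is proved in theorems 6.1.4 and 6.2.1.

### 1.2. Background.

For two two-row shapes there are formulas of Remmel and Whitehead [RW] and of Rosas [Ro], and a positive rule of Blasiak, Mulmuley and Sohoni [BMS]. Ballantine and Orellana [BO] give a rule for $g((N-j,j),\mu,\nu)$ when $\mu$ has at least $2j-1$ rows or columns. Fei [Fe] treats arbitrary $\mu,\nu$, but obtains a difference of two lattice point counts. Pak, Panova and Swanson [PPS] give a positive rule when $\mu=\nu$ is a rectangle, by organising the iteration of O'Hara's decomposition into trees. The trees in §6 are a compressed form of that idea. For Kronecker coefficients in general one knows membership of $\mathsf{GapP}$ [BI], which allows a subtraction.

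Our setting comes from van Leeuwen [vL]. He constructs a correspondence between matrices with entries in $\mathbb N^r$ and pairs of $r$-ribbon tableaux, under which the colours of the entries add up to the spin. Following Fomin [Fo], he reduces the task to a bijection for single strips. That bijection is realised by a bus with several decks, which passes once along a doubly infinite bit sequence. The spin is accounted for by a sum that telescopes along the route.

We work with the same matrices, and borrow the image of the bus. Our output is a pair of ordinary tableaux, together with an object that carries all the spin. The road now has a family of bit strings at each stop, and the bus has infinitely many decks.

The objects along the road are the rigged configurations of Kerov, Kirillov and Reshetikhin [KKR, KR], and the motion of a single passenger is their box removal algorithm. The general theory is in [KSS]. Kirillov [Ki1, Ki2] has given a formula of the same kind as our corollary 5.2.2, and has used it for the unimodality of the polynomial concerned. We therefore claim no priority for the generating series identity. What we believe to be new is the rule 6.1.4, its complexity bound, and the correspondence 6.1.5. The proofs use only the RSK correspondence and standard facts on Schur functions, for which we refer to [St2, Chapter 7].

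In §2 we recall these facts. In §3 we define the objects that carry the spin, and in §4 we give the bijection for one strip. The Knuth correspondence is assembled in §5, and the Kronecker rule is derived in §6.

## 2. Review of Knuth correspondences and Kronecker coefficients.

### 2.1. Matrices with entries in $\mathbb N^r$.

Put $[r]=\{0,\dots,r-1\}$, and let $\chi(C)$ be $1$ or $0$ according as the condition $C$ holds or not. Alphabets are finite totally ordered sets, and tableaux are semistandard.

For alphabets $I,J$, the RSK correspondence [Kn] is a bijection from $I\times J$ matrices over $\mathbb N$ to pairs of tableaux of equal shape, over $I$ and $J$ respectively. The weights of the tableaux are the row sums and the column sums of the matrix.

A matrix $B$ with entries in $\mathbb N^r$ can be viewed as a matrix over $\mathbb N$ with rows indexed by $[r]\times I$. We call $i\in[r]$ the *colour*. If $|B|_i$ is the sum of all components of colour $i$, we put
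$$\sigma(B)=\sum_{i\in[r]}(2i-r+1)\,|B|_i .$$

The Kronecker coefficients are symmetric in their three arguments, and satisfy
$$s_\nu(XZ)=\sum_{\lambda,\mu}g(\lambda,\mu,\nu)\,s_\lambda(Z)\,s_\mu(X),\tag{1}$$
where $XZ$ is the set of products of one variable from $X$ and one from $Z$. For $\lambda$ with at most two parts,
$$s_\lambda(q^{-1},q)=q^d+q^{d-2}+\dots+q^{-d}=G(1,d),\qquad d=\lambda_1-\lambda_2.\tag{2}$$

### 2.2. Strings with a single bit 1.

A string in $W(1,p)$ is determined by the number $t$ of bits $0$ after its bit $1$, and it has spin $p-2t$. We shall need the Clebsch–Gordan rule in bijective form.

**2.2.1. Lemma.** *For $h,p\in\mathbb N$ there is a spin-preserving bijection*
$$W(1,h)\times W(1,p)\longrightarrow\bigsqcup_{0\le b\le\min(h,p)}W(1,h+p-2b).$$

*Proof.* Send $(t,t')$ to the element $t''=t+t'-b$ of the component $b=\min(t',h-t)$. The inverse sends $(b,t'')$ to $(t'',b)$ if $t''\le h-b$, and to $(h-b,\;t''-h+2b)$ otherwise. Finally $(h-2t)+(p-2t')=(h+p-2b)-2t''$. ∎

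## 3. Frames and arrays.

### 3.1. Definitions.

For a partition $\pi$, let $m_k(\pi)$ be the multiplicity of the part $k$, and $\pi'_k$ the length of column $k$. Let $S_k(\pi)=\sum_i\min(k,\pi_i)$ be the number of squares in the first $k$ columns. Thus $S_1(\pi)$ is the number of parts, and $S_k(\pi)$ is a concave, weakly increasing function of $k$.

A *site* is a pair $(k,n)$ with $k\ge1$ and $n\in\mathbb Z$. We call $k$ its *deck* and $n$ its *stop*.

**3.1.1. Definition.** *Let $r\in\mathbb N$. An $r$-frame is a sequence $\kappa=(\kappa^n)_{n\in\mathbb Z}$ of partitions, constant for $n\ll0$ and empty for $n\gg0$, such that at every site the number*
$$v^n_k=S_k(\kappa^{n-1})-2S_k(\kappa^n)+S_k(\kappa^{n+1})+rk\,\chi(n=0)\tag{3}$$
*is non-negative. Put $m^n_k=m_k(\kappa^n)$. An $r$-array $A$ on this frame is a family of strings $w^n_k\in W(m^n_k,v^n_k)$, one for each site.*

A site is *active* if $m^n_k$ and $v^n_k$ are both positive. There are finitely many active sites. At any other site the string is forced and has spin $0$. We may therefore define $\sigma(A)=\sum\sigma(w^n_k)$. The strings of an array determine its frame.

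Put $\rho_n=|\kappa^{n-1}|-|\kappa^n|$. For large $k$, equation (3) reads
$$v^n_k=\rho_n-\rho_{n+1}+rk\,\chi(n=0).\tag{4}$$
Call a finitely supported integer sequence $\rho$ a *profile* if $\rho_n\ge\rho_{n+1}$ for all $n\ne0$. By (4), every frame has a profile. A profile is the same thing as a pair of partitions
$$\alpha=(-\rho_0,-\rho_{-1},\dots),\qquad \nu=(\rho_1,\rho_2,\dots).$$
The value $\mu$ of $\kappa^n$ for $n\ll0$ is the *tail* of the frame, and $(\mu,\alpha,\nu)$ is its *type*. One has $|\mu|+|\alpha|=|\kappa^0|=|\nu|$.

Set $v^n_0=0$. Since $S_{k-1}-2S_k+S_{k+1}=-m_k$, taking second differences in (3) gives
$$2(m^n_k+v^n_k)=v^n_{k-1}+v^n_{k+1}+m^{n-1}_k+m^{n+1}_k .$$
All terms are non-negative, which proves the following.

**3.1.2. Lemma.** *In an array, $w^n_k$ is non-empty as soon as one of $w^n_{k\pm1}$ contains a $0$, or one of $w^{n\pm1}_k$ contains a $1$.* ∎

### 3.2. Examples.

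There are two $2$-frames of type $((3,2,1),\emptyset,(3,2,1))$. Both have
$$\kappa^n=(3,2,1)\ \ (n<0),\qquad\kappa^1=(2,1),\qquad\kappa^2=(1),\qquad\kappa^n=\emptyset\ \ (n>2).$$

| $\kappa^0$ | active sites $(k,n)$ | their values $(m,v)$ |
|---|---|---|
| $(3,2,1)$ | $(1,0),\ (2,0),\ (3,0)$ | $(1,1),\ (1,2),\ (1,3)$ |
| $(2,2,2)$ | $(2,-1),\ (2,1)$ | $(1,1),\ (1,1)$ |

These give the two terms displayed in §1.1.

### 3.3. Lowering $r$.

The bijection of §4 will empty the tail, while $\alpha$ grows. The next proposition then turns $\alpha$ into a new tail, at the cost of one colour.

**3.3.1. Proposition.** *Let $r\ge1$. For an $r$-frame $\kappa$ of type $(\emptyset,\alpha,\nu)$, define $\hat\kappa$ by adjoining the parts $\alpha_1,\dots,\alpha_n$ to $\kappa^{-n}$ for each $n\ge1$. Then $\kappa\mapsto\hat\kappa$ is a bijection onto the $(r-1)$-frames of type $(\alpha,\emptyset,\nu)$. The two frames have the same active sites, with the same values $(m,v)$. Hence there is a spin-preserving bijection between the arrays of these two types.*

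*Proof.* Nothing changes at positive stops. With the convention $\alpha_0=\infty$, we have for $n\ge0$
$$\hat v^{-n}_k=v^{-n}_k+\min(k,\alpha_{n+1})-\min(k,\alpha_n).\tag{5}$$

We first show, by descending induction on $n\geq 0$, that all parts of $\kappa^{-n}$ are at most $\alpha_{n+1}$. This is clear for large $n$. Take $k=\alpha_{n+2}$. By induction $\kappa^{-n-1}$ and $\kappa^{-n-2}$ lie in the first $k$ columns, so $v_k^{-n-1}\ge0$ gives
$$S_k(\kappa^{-n})\ge 2|\kappa^{-n-1}|-|\kappa^{-n-2}|=|\kappa^{-n}|-\alpha_{n+1}+\alpha_{n+2}.$$
(For $k=0$ both sides vanish.) At most $\alpha_{n+1}-\alpha_{n+2}$ squares of $\kappa^{-n}$ therefore lie beyond column $\alpha_{n+2}$, which proves the bound.

Next we show that $\hat v^{-n}_k\ge0$. For $k\le\alpha_{n+1}$ we have $\hat v_k^{-n}=v_k^{-n}$ by (5). Let $k\ge\alpha_{n+1}$. If $n=0$, then $\hat v^0_k$ is a constant plus $S_k(\kappa^1)+(r-1)k$, so it increases weakly with $k$. If $n\ge1$, then
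$$\hat v^{-n}_k=S_k(\kappa^{-n+1})-|\kappa^{-n}|-\min(k,\alpha_n).$$
This vanishes for $k\ge\alpha_n$. On the interval $\alpha_{n+1}\le k\le\alpha_n$ it is concave, and non-negative at both ends. So $\hat\kappa$ is an $(r-1)$-frame, and its type is $(\alpha,\emptyset,\nu)$.

Now compare the two frames at a site $(k,-n)$. We can have $\hat m\ne m$ only if $k\ge\alpha_n$, and then $\hat v=0$. If $k>\alpha_{n+1}$, then $m=0$, so the site is active in neither frame. If $k\le\alpha_{n+1}$, then $\hat v=v$, so either $\hat m=m$ or the site is again active in neither.

It remains to prove surjectivity. Let $\hat\kappa$ be any $(r-1)$-frame of type $(\alpha,\emptyset,\nu)$. All $\hat\kappa^{-n}$ with $n\ge0$ have size $|\alpha|$. Write $c_k(n)$ for the length of column $k$ of $\hat\kappa^{-n}$, and put
$$D_k(n)=S_k(\hat\kappa^{-n})-S_k(\hat\kappa^{-n-1}).$$
Since $D_k(n)-D_k(n+1)=\hat v_k^{-n-1}$, the sequence $D_k(n)$ decreases weakly to $0$. We claim that for all $k\ge0$
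$$D_k(n)=0\ \text{ for }n\ge\alpha'_{k+1},\qquad c_{k+1}(n)\ge\min(n,\alpha'_{k+1})\ \text{ for }n\ge\alpha'_{k+2}.\tag{6}$$

This is clear for $k\ge|\alpha|$, and we use descending induction on $k$. Put $p=\alpha'_{k+2}$. For $n\ge p$, the partition $\hat\kappa^{-n}$ has by induction the same values of $S_{k+1}$ and $S_{k+2}$ as $\alpha$. Therefore $c_{k+1}(p)\ge c_{k+2}(p)=p$, and
$$c_{k+1}(n+1)-c_{k+1}(n)=D_k(n)\qquad(n\ge p).$$
So from $n=p$ onwards, $c_{k+1}(n)$ increases strictly until it reaches its final value $\alpha'_{k+1}$. This gives (6).

Fix $n$. By the first part of (6), $S_k(\hat\kappa^{-n})=S_k(\alpha)$ for all $k\ge\alpha_{n+1}$. So $\hat\kappa^{-n}$ and $\alpha$ have the same parts exceeding $\alpha_{n+1}$. If $\alpha_{n+1}>0$, the second part of (6), with $k+1=\alpha_{n+1}$, shows that $\hat\kappa^{-n}$ has at least $n$ parts that are at least $\alpha_{n+1}$. In either case its first $n$ parts are $\alpha_1,\dots,\alpha_n$. Deleting them defines $\kappa$, which is an $r$-frame since $v\ge\hat v$ by (5). ∎

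**3.3.2. Corollary.** *In any frame of type $(\mu,\emptyset,\nu)$, one has $\kappa^{-n}=\mu$ for $n\ge S_1(\mu)$, and $\kappa^n=\emptyset$ for $n\ge S_1(\nu)$.*

*Proof.* In the first case $\kappa^{-n}$ has size $|\mu|$, and it contains all parts of $\mu$ by the proposition. In the second case $\kappa^n$ has size $0$. ∎

## 4. A spin preserving bijection for strips.

Throughout this section $r\ge1$, and all arrays are $r$-arrays.

### 4.1. Informal description, examples.

Choose a part $\ell$ of the tail. A passenger boards far to the left, on deck $\ell$, and at each site erases the last bit of the string found there. If that bit is $1$, the passenger rides on to the next stop. If it is $0$, the passenger climbs one deck. At some stop $e$ the climbing never ends, and we say that the passenger *exits* there.

The trip also leaves a record. Whenever the passenger arrives at a site $(k,n)$ with $k\geq2$, a bit is appended at $(k-1,n-1)$. It is a $1$ for an arrival from the left, and a $0$ for an arrival from below. Reading these bits backwards retraces the trip.

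As an example, take the second frame of §3.2, with $w^{-1}_2=10$ and $w^1_2=01$, so that $\sigma=0$. A passenger boarding on deck $2$ rides to stop $-1$, erases a $0$ there, and climbs to deck $3$. The string there is $1$, so the passenger rides on to stop $0$. Only bits $0$ are found there from deck $3$ upwards, so $e=0$. The new frame has tail $(3,1,1)$ and $\kappa^{-1}=(2,2,1)$. Its only active site is $(2,1)$, which still holds $01$. The spin has increased by $1$.

Now start instead with $w_2^{-1}=01$ and $w^1_2=10$. The passenger stays on deck $2$ until stop $1$, and exits there. The new array has $w^0_1=01$ and $w^0_2=110$ at its active sites, so the spin has decreased by $1$. We shall see that the change of spin depends only on whether $e>0$.

### 4.2. Formal description.

As in [vL], we describe the procedure by a relation between its input and output, so that both directions are defined at once.

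**4.2.1. Definition.** *A route is a weakly increasing sequence $(\ell_n)_{n\in\mathbb Z}$ in $\{1,2,\dots,\infty\}$ that has a constant finite value $\ell$ for $n\ll0$ and equals $\infty$ for $n\gg0$. Its entry is $\ell$, and its exit is the least $e$ with $\ell_e=\infty$. A trip from an array $A$ to an array $\tilde A$ is a route such that at every site $w^n_k=ux$ and $\tilde w^n_k=u\tilde x$ for some string $u$, where*
$$x=\begin{cases}0&\text{if }\ell_{n-1}\le k<\ell_n,\\1&\text{if }k=\ell_n,\\ \text{empty}&\text{otherwise,}\end{cases}\qquad
\tilde x=\begin{cases}0&\text{if }\ell_n\le k<\ell_{n+1},\\1&\text{if }k=\ell_n-1,\\ \text{empty}&\text{otherwise.}\end{cases}$$

Let $\varepsilon_e$ be the sequence with a term $1$ at index $e$ and terms $0$ elsewhere.

**4.2.2. Lemma.**

1. *For an array $A$ and a part $\ell$ of its tail, there is a unique trip from $A$ with entry $\ell$.*
2. *For an array $\tilde A$ with profile $\tilde\rho$, and $e$ such that $\tilde\rho+\varepsilon_e$ is a profile, there is a unique trip to $\tilde A$ with exit $e$.*

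*In any trip, the tail loses a square in column $\ell$, and $\rho=\tilde\rho+\varepsilon_e$.*

*Proof.* Suppose two families of strings are related by a route as in the definition. Counting bits $1$, we see that for $n<e$ the partition $\tilde\kappa^n$ is obtained from $\kappa^n$ by lowering a part $\ell_n$ by one. For $n\ge e$ the two partitions are equal. This gives the last statement.

It also gives $S_k(\tilde\kappa^n)=S_k(\kappa^n)-\chi(\ell_n\le k)$. The expression (3) therefore changes by
$$-\chi(\ell_{n-1}\le k<\ell_n)+\chi(\ell_n\le k<\ell_{n+1}),$$
which is exactly the change in the number of bits $0$. So if one family is an array, then so is the other. It remains to see that in each case there is a unique route for which the prescribed final bits are present.

(1) For $n\ll0$ the strings contain no bits $0$ and $m^n_\ell>0$, so $\ell_n=\ell$ is both forced and possible. Suppose $\ell_{n-1}$ is known and finite. Then $\ell_n$ must be the least $k\ge\ell_{n-1}$ for which $w^n_k$ does not end in $0$, or $\infty$ if there is none. For this $k$, either $k=\ell_{n-1}$ and $w^{n-1}_k$ contains a $1$, or $w^n_{k-1}$ contains a $0$. By lemma 3.1.2 the string $w^n_k$ is non-empty, so it ends in $1$ as required. The value $\infty$ is reached, because there are no bits $1$ for $n\gg0$.

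(2) The hypothesis says that $e=1$ or $\tilde\rho_{e-1}>\tilde\rho_e$. By (4) and $r\ge1$, the string $\tilde w^{e-1}_k$ is then a non-empty string of bits $0$ for all large $k$. We determine $\ell_n$ for $n=e-1,e-2,\dots$ in turn. The number $\ell_n-1$ must be the greatest $k$ with $1\le k<\ell_{n+1}$ for which $\tilde w^n_k$ does not end in $0$, or $0$ if there is none. For such $k\ge1$, either $k=\ell_{n+1}-1$ and $\tilde w^{n+1}_k$ contains a $1$, or $\tilde w^n_{k+1}$ contains a $0$. So $\tilde w^n_k$ is non-empty and ends in $1$. The positive integers $\ell_n$ decrease weakly as $n\to-\infty$, so they are eventually constant. ∎

The next lemma is the conservation law.

**4.2.3. Lemma.** *For a trip from $A$ to $\tilde A$ with exit $e$, one has $\sigma(\tilde A)-\sigma(A)=1-r\,\chi(e>0)$.*

*Proof.* Appending a $1$ to a string raises its spin by its number of bits $0$. Appending a $0$ lowers its spin by its number of bits $1$. So for $n<e$, the total change of spin at stop $n$ is
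$$\Delta_n=\sum_{\ell_{n-1}\le k<\ell_n}m^n_k\;-\;v^n_{\ell_n}\;+\;\tilde v^n_{\ell_n-1}\;-\sum_{\ell_n\le k<\ell_{n+1}}\tilde m^n_k .$$
Let $c^n_k$ be the length of column $k$ of $\kappa^n$, with $c^n_\infty=0$. The two sums are respectively
$$c^n_{\ell_{n-1}}-c^n_{\ell_n}\qquad\text{and}\qquad c^n_{\ell_n}-c^n_{\ell_{n+1}}-\chi(\ell_n<\ell_{n+1}).$$
Moreover $\tilde v^n_{\ell_n-1}=v^n_{\ell_n-1}-\chi(\ell_{n-1}<\ell_n)$, and by (3)
$$v^n_{\ell_n}-v^n_{\ell_n-1}=c^{n-1}_{\ell_n}-2c^n_{\ell_n}+c^{n+1}_{\ell_n}+r\,\chi(n=0).$$
Substituting, we find
$$\Delta_n=E_{n-1}-E_n-r\,\chi(n=0),\qquad\text{where}\quad E_n=c^{n+1}_{\ell_n}-c^n_{\ell_{n+1}}-\chi(\ell_n<\ell_{n+1}).$$
At stop $e$ only bits $0$ are erased, and the change is $c^e_{\ell_{e-1}}=E_{e-1}+1$. Later stops are unaffected. Since $E_n=0$ for $n\ll0$, the sum telescopes to the stated value. ∎

To pass from squares to strips, we compare successive trips.

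**4.2.4. Lemma.** *Let a trip with entry $\ell$ and exit $e$ be followed by a trip with entry $\ell^*$ and exit $e^*$. Then $\ell^*<\ell$ if and only if $e^*\ge e$.*

*Proof.* Let the routes be $(\ell_n)$ and $(\ell^*_n)$, and consider the array between the two trips.

Suppose $\ell^*<\ell$. We show by induction that $\ell^*_n<\ell_n$ for all $n<e$. If this holds at $n-1$, then $\ell^*_{n-1}\le\ell_n-1$. The first trip left a final $1$ at $(\ell_n-1,n)$, and the second passenger cannot climb past it. Hence $\ell^*_{e-1}$ is finite, and $e^*\ge e$.

Suppose $\ell^*\ge\ell$. We show by induction that $\ell^*_n\ge\ell_{n+1}$ for all $n$. If $\ell^*_{n-1}\ge\ell_n$, then the final bits $0$ left at the sites $(k,n)$ with $\ell_n\le k<\ell_{n+1}$ force $\ell^*_n\ge\ell_{n+1}$. Hence $\ell^*_{e-1}=\infty$, and $e^*<e$. ∎

**4.2.5. Theorem.** *Fix partitions $\mu^-,\alpha,\nu$. There is a bijection between*

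- *the arrays $A$ of type $(\mu,\alpha,\nu)$, for all $\mu$ such that $\mu/\mu^-$ is a horizontal strip, and*
- *the arrays $A^-$ of type $(\mu^-,\alpha^+,\nu^-)$, for all $\alpha^+,\nu^-$ such that $\alpha^+/\alpha$ and $\nu/\nu^-$ are horizontal strips.*

*Under this bijection $|\mu/\mu^-|=|\alpha^+/\alpha|+|\nu/\nu^-|$, and*
$$\sigma(A)=\sigma(A^-)-|\alpha^+/\alpha|+(r-1)\,|\nu/\nu^-|.\tag{7}$$

*Proof.* Consider finite sequences of consecutive trips, from an array $A$ with profile $\rho$ given by $(\alpha,\nu)$ to an array $A^-$ with tail $\mu^-$. By lemma 4.2.4, the entries decrease strictly if and only if the exits increase weakly. We show that the sequences with these properties are in bijection with both sets.

Removing squares from $\mu$ in strictly decreasing order of column removes a horizontal strip, and every horizontal strip is removed in this way exactly once. By lemma 4.2.2(1), the sequences correspond to the first set.

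Read backwards, a sequence starts from the profile $\rho^-$ of $A^-$ and adds terms $\varepsilon_e$, in weakly decreasing order of $e$, until $\rho$ is reached. The exits are thus determined by $\rho-\rho^-$. This is possible with profiles at all intermediate stages exactly when $\rho_n\ge\rho^-_n$ for all $n$, and $\rho^-_n\ge\rho_{n+1}$ for all $n\ne0$. These conditions say that $\alpha^+/\alpha$ and $\nu/\nu^-$ are horizontal strips. By lemma 4.2.2(2), the sequences correspond to the second set.

An exit $e\le0$ adds a square to $\alpha$, and an exit $e>0$ removes one from $\nu$. So (7) follows from lemma 4.2.3. ∎

The passengers for one strip can all travel in the same bus. By the proof of lemma 4.2.4, each stays strictly below the preceding one while both are aboard. In particular, none reads a bit $0$ appended by another. So the theorem can be carried out in a single passage from left to right, with at most one passenger on each deck, serving the decks from the top down at each stop.

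## 5. The Knuth correspondence.

### 5.1. Removing the colours.

For an alphabet $I$, let $I_r$ be the set $[r]\times I$, ordered first by colour. Within colour $i$ we use the order of $I$ if $r-1-i$ is even, and the opposite order if it is odd. Thus $I_r$ consists of $(I^{\rm op})_{r-1}$ followed by $\{r-1\}\times I$. For a tableau $T$ over $I_r$, let $\sigma(T)$ be the sum of $2i-r+1$ over the colours $i$ of its entries.

**5.1.1. Theorem.** *Let $r\in\mathbb N$ and let $\nu$ be a partition. There is a bijection from the tableaux $T$ of shape $\nu$ over $I_r$ to the pairs $(P,A)$, where $P$ is a tableau over $I$ of some shape $\mu$, and $A$ is an $r$-array of type $(\mu,\emptyset,\nu)$. The weight of $P$ is that of $T$ with the colours forgotten, and $\sigma(A)=\sigma(T)$.*

*Proof.* We use induction on $r$. For $r=0$, equation (4) shows that the profile of a frame is weakly decreasing everywhere, and hence zero. So the only $0$-frame is empty, and the statement holds.

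Let $r\ge1$, and start from $(P,A)$. View $P$ as a chain of horizontal strips, and remove these by theorem 4.2.5, beginning with the largest letter. For each letter, record the strip removed from $\nu$ and the strip added to $\alpha$. We obtain

- a skew tableau $T^+$ over $I$, of some shape $\nu/\nu^-$;
- a tableau $P^-$ over $I^{\rm op}$, of some shape $\alpha$;
- an $r$-array of type $(\emptyset,\alpha,\nu^-)$.

Each step is bijective, so every such triple arises exactly once. The weights of $T^+$ and $P^-$ add up to that of $P$.

Proposition 3.3.1 turns the array into an $(r-1)$-array $\hat A$ of type $(\alpha,\emptyset,\nu^-)$. By induction, $(P^-,\hat A)$ corresponds to a tableau $T^-$ of shape $\nu^-$ over $(I^{\rm op})_{r-1}$. Give the entries of $T^+$ the colour $r-1$, and join it to $T^-$ to form $T$. By (7),
$$\sigma(A)=\sigma(\hat A)-|\alpha|+(r-1)\,|\nu/\nu^-| .$$
An entry of colour $i$ in $T^-$ therefore contributes $(2i-r+2)-1$ to $\sigma(A)$, and an entry of $T^+$ contributes $r-1$. Hence $\sigma(A)=\sigma(T)$. ∎

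### 5.2. Consequences.

Apply the RSK correspondence with row alphabet $I_r$, and then theorem 5.1.1 to the first tableau. This gives our Knuth correspondence.

**5.2.1. Corollary.** *There is a bijection from the $I\times J$ matrices $B$ with entries in $\mathbb N^r$ to the triples $(P,Q,A)$, where $P,Q$ are tableaux over $I,J$ of some shapes $\mu,\nu$, and $A$ is an $r$-array of type $(\mu,\emptyset,\nu)$. The weights of $P$ and $Q$ are the row and column sums of $B$, taken over all colours, and $\sigma(A)=\sigma(B)$.* ∎

This proves the identity in the abstract.

**5.2.2. Corollary.** *For partitions $\mu,\nu$ of the same number,*
$$\sum_\lambda g(\lambda,\mu,\nu)\,s_\lambda(q^{1-r},q^{3-r},\dots,q^{r-1})=\sum_\kappa\ \prod_{(k,n)\text{ active}}G(m^n_k,v^n_k),$$
*where $\kappa$ runs over the $r$-frames of type $(\mu,\emptyset,\nu)$.*

*Proof.* The generating series of the tableaux $T$ in theorem 5.1.1 is $s_\nu(XZ)$, with $Z=(q^{1-r},q^{3-r},\dots,q^{r-1})$. Take $|I|\ge|\nu|$, and compare the coefficients of $s_\mu(X)$ using (1). ∎

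The case of a single letter gives a decomposition of the sets $W(m,v)$ themselves. Its generating series is the form of O'Hara's theorem given by Zeilberger [Ze].

**5.2.3. Corollary.** *For $m\ge1$ and $v\ge0$ there is a spin-preserving bijection*
$$W(m,v)\longrightarrow\bigsqcup_{\substack{\pi\vdash m\\ 2S_1(\pi)\le v+2}}\ \prod_{k\,:\,m_k(\pi)>0}W\big(m_k(\pi),\,(v+2)k-2S_k(\pi)\big).$$

*Proof.* Take $|I|=1$, $\nu=(m)$ and $r=v+1$ in theorem 5.1.1. A string in $W(m,v)$ corresponds to the one-row tableau that lists, for each bit $1$, the number of bits $0$ before it. This preserves the spin.

On the other side, $\mu=(m)$ and $P$ is unique. By corollary 3.3.2, the frame has $\kappa^n=(m)$ for $n<0$ and $\kappa^n=\emptyset$ for $n>0$. So it is given by a partition $\pi=\kappa^0$ of $m$. At stops other than $0$, the inequalities hold automatically and there are no active sites. For $k\le m$ we have
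$$v^0_k=(v+2)k-2S_k(\pi)\ge k\,v^0_1,$$
and $v^0_k$ increases for $k\ge m$. The only condition on $\pi$ is therefore $v^0_1\ge0$. ∎

## 6. Kronecker coefficients.

### 6.1. The rule.

We now take $r=2$, and apply corollary 5.2.3 at each active site until only strings with a single bit $1$ remain. The choices made are recorded in trees.

**6.1.1. Definition.** *There is one $(1,v)$-tree, which is a leaf of length $v$. For $m\ge2$, an $(m,v)$-tree consists of*

- *a number $j\in\mathbb N$ and a partition $\pi\ne(1^m)$ of $m$, such that $u=v+2-2j(m-1)$ satisfies $u\ge2S_1(\pi)$;*
- *for each distinct part $k$ of $\pi$, an $\big(m_k(\pi),\,uk-2S_k(\pi)\big)$-tree.*

*Its leaves are those of these subtrees, listed by increasing $k$.*

The recursion is well founded, since $m_k(\pi)<m$.

**6.1.2. Lemma.** *There is a spin-preserving bijection from $W(m,v)$ to the disjoint union, over all $(m,v)$-trees, of the products $\prod W(1,p)$, where $p$ runs over the lengths of the leaves of the tree.*

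*Proof.* We use induction on $m$, the case $m=1$ being trivial. Let $m\ge2$. In corollary 5.2.3, the term $\pi=(1^m)$ is $W(m,v-2(m-1))$, and it is present exactly when $v-2(m-1)\ge0$. Apply the corollary again whenever the image lies in that term. After some number $j$ of repetitions, the image lies in a term with $\pi\ne(1^m)$. The pairs $(j,\pi)$ that occur are precisely those of the definition. Now apply the induction hypothesis to each factor. ∎

**6.1.3. Definition.** *A certificate of type $(\mu,\nu)$ and level $d$ consists of the following.*

1. *A $2$-frame of type $(\mu,\emptyset,\nu)$.*
2. *An $(m^n_k,v^n_k)$-tree for each active site $(k,n)$. Let $p_1,\dots,p_s$ be the lengths of all the leaves, the sites being ordered first by $n$ and then by $k$.*
3. *Integers $b_1,\dots,b_s$ such that the levels defined by $h_0=0$ and $h_i=h_{i-1}+p_i-2b_i$ satisfy*
$$0\le b_i\le\min(h_{i-1},p_i)\quad(1\le i\le s),\qquad h_s=d .$$

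**6.1.4. Theorem.** *Let $\lambda,\mu,\nu$ be partitions of $N$, with $\lambda$ having at most two parts. Then $g(\lambda,\mu,\nu)$ is the number of certificates of type $(\mu,\nu)$ and level $\lambda_1-\lambda_2$.*

*Proof.* Take a $2$-array of type $(\mu,\emptyset,\nu)$, and apply lemma 6.1.2 at each active site. Then merge the resulting strings from left to right by lemma 2.2.1, starting from the single element of $W(1,0)$. This gives a spin-preserving bijection from these arrays to the pairs consisting of a certificate of type $(\mu,\nu)$, of some level $d$, and an element of $W(1,d)$.

Let $C_d$ be the number of certificates of level $d$. By corollary 5.2.2 and (2),
$$\sum_{d\ge0}C_d\,G(1,d)=\sum_{\lambda=(\lambda_1,\lambda_2)\vdash N}g(\lambda,\mu,\nu)\,G(1,\lambda_1-\lambda_2).$$
The polynomials $G(1,d)$ are linearly independent, and $\lambda$ is determined by $N$ and $\lambda_1-\lambda_2$. The theorem follows. ∎

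Consider again the frames of §3.2. The first has leaves of lengths $1,2,3$, and its possible sequences of levels $(h_1,h_2,h_3)$ are
$$(1,3,6),\ (1,3,4),\ (1,3,2),\ (1,3,0),\ (1,1,4),\ (1,1,2).$$
The second has leaves of lengths $1,1$, and the sequences $(1,2)$ and $(1,0)$. So for $\mu=\nu=(3,2,1)$ and $\lambda=(6),(5,1),(4,2),(3,3)$, the coefficients are $1,2,3,2$.

The proof also shows that every level that occurs has the form $\lambda_1-\lambda_2$ with $\lambda\vdash N$. An element of $W(1,d)$ can then be identified with a tableau of shape $\lambda$ over $\{0,1\}$: take the one in which the number of entries $1$ minus the number of entries $0$ equals the spin. Combining this with corollary 5.2.1 gives the following.

**6.1.5. Corollary.** *There is a bijection from the $\{0,1\}\times I\times J$ tables of natural numbers to the quadruples $(R,P,Q,C)$. Here $R,P,Q$ are tableaux over $\{0,1\},I,J$, of some shapes $\lambda,\mu,\nu$ of equal size, and $C$ is a certificate of type $(\mu,\nu)$ and level $\lambda_1-\lambda_2$. The weights of $R,P,Q$ are the plane sums of the table in the three directions.* ∎

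### 6.2. The size of a certificate.

**6.2.1. Theorem.** *The function $g(\lambda,\mu,\nu)$, restricted to $\lambda$ with at most two parts, is in $\#\mathsf P$ when the partitions are given as lists of binary numbers.*

*Proof.* Let $\mu$ and $\nu$ have size $N$ and at most $L$ parts, with $L\ge1$. We show that a certificate can be written down and checked in time polynomial in $L$ and $\log N$.

By corollary 3.3.2, only the $\kappa^n$ with $|n|<L$ need to be listed. Put $f_n=S_1(\kappa^{n-1})-S_1(\kappa^n)$. The inequalities $v^n_1\ge0$ say that $f_n\ge f_{n+1}$ for $n\ne0$, and that $f_1\le f_0+2$. Since $f$ has finite support, $f_n\le0$ for $n\le0$, and $0\le f_n\le2$ for $n\ge1$. Hence every $\kappa^n$ has at most $2L$ parts.

The inequalities (3) need checking only for $|n|\le L$. For fixed $n$, the number $v^n_k$ is a piecewise linear function of $k$. It vanishes at $k=0$, it has breaks only at parts of $\kappa^{n-1},\kappa^n,\kappa^{n+1}$, and it is weakly increasing beyond the last break. It suffices to check it at those parts.

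There are $O(L^2)$ active sites, each with $m\le2L$ and $v\le4N$. An $(m,v)$-tree has at most $m$ vertices, by induction, because $\sum_km_k(\pi)\le m-1$. The product $m(v+2)$ does not increase on passing to a subtree, because $k\,m_k(\pi)\le m$. So each vertex carries a partition of a number at most $2L$, and integers that are $O(LN)$.

Thus a certificate consists of polynomially many integers, each bounded by a polynomial in $L$ and $N$. Listing them in a fixed order gives each certificate a unique encoding, and all conditions on it are explicit equations and inequalities. Theorem 6.1.4 completes the proof. ∎

### 6.3. Asymmetric correspondences.

Since $g(\lambda',\mu,\nu)=g(\lambda,\mu,\nu')$, theorem 6.1.4 also gives a rule when one of the shapes has at most two columns. To obtain the matching bijection, replace the RSK correspondence in §5.2 by Knuth's correspondence for matrices with entries $0$ and $1$, which produces tableaux of conjugate shapes. Corollary 5.2.1 then holds for matrices with entries in $\{0,1\}^r$, and corollary 6.1.5 for tables with entries in $\{0,1\}$. In both cases $Q$ has shape $\nu'$ instead of $\nu$.

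## 7. Conclusion.

We have obtained a positive rule for all Kronecker coefficients in which one shape has at most two rows or at most two columns. The essential point is that the spin of a matrix with entries in $\mathbb N^r$ can be transferred to a family of independent bit strings, each symmetric about spin $0$. The same transfer, applied to those strings, then completes the decomposition.

The general Kronecker problem is not settled by this method. For $r\ge3$ the spin sees only the specialisation $s_\lambda(q^{1-r},\dots,q^{r-1})$, and these specialisations are no longer linearly independent. A rule for three rows would need a correspondence that keeps track of more than one statistic on the colours.
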